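\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\title{Groups of finite exponent and proper actions on quasi-median graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every finitely generated group is the quotient of a finitely generated group acting metrically properly on a Hamming graph, and hence on a CAT(0) cube complex, by a solvable normal subgroup of derived length at most three and of exponent dividing $8$. The bound on the derived length is optimal. As a consequence, there exist infinite finitely generated groups of finite exponent, and infinite finitely generated amenable torsion groups, that act metrically properly on CAT(0) cube complexes.
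\end{abstract}

\tableofcontents

\section{Introduction}

By Stallings' theorem, a finitely generated group that is coarsely separated by a finite subgroup acts on a tree. Sageev \cite{Sag95} showed that an arbitrary codimension-one subgroup yields an action on a median graph, i.e.\ on the one-skeleton of a CAT(0) cube complex. Genevois \cite{Gen26} recently showed that, in the same way, coarsely separating subgroups correspond to actions on quasi-median graphs and on Hamming graphs. An action on a tree gives a splitting, and so says a great deal about the algebra of the group. One would like to know how much algebra is left in the more general actions.

In finite dimension, quite a lot is left. There is a Tits alternative \cite{SW05}, and finitely generated torsion groups have bounded orbits \cite{Sag95}. The latter remains true for all median graphs without infinite cubes \cite{GLU24}. However, the graphs produced by coarsely separating subgroups usually do contain infinite cubes, and torsion groups may act on them with unbounded orbits. This is the case for the first Grigorchuk group (see \cite{Cor13}). By a theorem of Osajda \cite{Osa18}, it is even the case for some groups of finite exponent.

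Unbounded orbits are a weak requirement, since they can be inherited from a quotient. The condition that constrains the whole group is properness. Throughout the article, an action of a group $G$ on a connected graph is \emph{proper} if it is metrically proper, i.e.\ if $\{g \in G \mid d(o,go) \leq n\}$ is finite for every vertex $o$ and every $n \geq 0$. Acting properly on a median graph is known as Property PW, and it implies the Haagerup property \cite{Cor13}. This leads to the Burnside problem for median graphs: must a finitely generated group of finite exponent that acts properly on a median graph be finite? More generally, does such an action impose any form of Tits alternative?

Our main result answers these questions. It shows that, modulo a solvable normal subgroup of finite exponent, a proper action imposes no restriction at all.

\begin{thm}\label{thm:Main}
Let $Q$ be a group generated by $k< \infty$ elements and let $m \geq 2$ be an integer. There exists a short exact sequence $1 \to K \to G \to Q \to 1$ such that:
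\begin{itemize}
	\item $G$ is generated by $k$ elements;
	\item $K$ is solvable of derived length $\leq 3$ and has exponent dividing $m^3$;
	\item $G$ acts properly on a Hamming graph in which every hyperplane has stabiliser $K$;
	\item $G$ acts properly on a median graph.
\end{itemize}
\end{thm}

The statement has the shape of the Rips construction \cite{Rip82}, which, combined with \cite{Wis04}, writes every finitely presented group as a quotient of a cubulated hyperbolic group. There the kernel contains non-abelian free subgroups. Here it is locally finite and satisfies a law. So $G$ inherits from $Q$ the properties of being torsion, having finite exponent, satisfying a law, and being amenable. In particular:

\begin{cor}\label{cor:Burnside}
Each of the following classes contains an infinite finitely generated group acting properly on a median graph:
\begin{itemize}
	\item non-amenable two-generated groups of exponent dividing $8n$, for any odd $n \geq 665$;
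	\item two-generated $p$-groups of finite exponent, for any prime $p$;
	\item amenable $2$-groups;
	\item non-exact groups of finite exponent.
\end{itemize}
\end{cor}

All these groups have the Haagerup property, so they satisfy the Baum--Connes conjecture with coefficients \cite{HK01}. Those of the third item are not elementary amenable \cite{Cho80}.

To our knowledge, no example was known in any of the four classes. The closest earlier results are the following. Osajda's actions \cite{Osa18} have unbounded orbits but are not proper. Schneeberger \cite{Sch22} studies actions of Grigorchuk groups that are proper in the weaker sense that cubes have finite stabilisers. Coulon and Guirardel have announced non-amenable finitely generated torsion groups acting properly on CAT(0) cube complexes; we have not seen a written account, and as far as we know no bound on the exponent is claimed. Non-exact groups with Property PW were first obtained by small cancellation \cite{AO14,Osa20}.

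Since $Q$ may have Kazhdan's Property (T) or contain expanders, we also get:

\begin{cor}\label{cor:Quotient}
Among finitely generated groups, neither the Haagerup property nor coarse embeddability into a Hilbert space passes to quotients by abelian normal subgroups, even of exponent two.
\end{cor}

Finally, we show that the derived length in Theorem~\ref{thm:Main} cannot be lowered. The next statement applies, for instance, to $Q= \mathrm{SL}_3(\mathbb{Z})$.

\begin{thm}\label{thm:Sharp}
Let $1 \to K \to G \to Q \to 1$ be a short exact sequence with $G$ finitely generated. Assume that $K$ is a metabelian torsion group and that $Q$ is an infinite finitely presented group with Property (T). Then $G$ does not act properly on a median graph.
\end{thm}

\paragraph{Outline of the proof of Theorem~\ref{thm:Main}.} Let $X$ be a Cayley graph of $Q$. For any extension $G \to Q$ with the same generators, the elements of $G$ are represented by paths in $X$. Call an edge of $X$ \emph{unavoidable} for $g \in G$ if it is crossed by all the paths representing $g$. Cutting the Cayley graph of $G$ along the preimage of an edge of $X$ gives a partition of $G$, that is, a character in the language of \cite{Gen26}. These partitions produce an action on a Hamming graph in which $g$ moves the basepoint by its number of unavoidable edges. So we need a small extension in which this number tends to infinity.

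The first layer of our extension records the \emph{flow} of a path: how many times, modulo $m$ and with signs, it crosses each edge. This is the homology cover used by Arzhantseva, Guentner and \v{S}pakula \cite{AGS12} and by Osajda \cite{Osa18}. It is not enough, because a short cycle far from the origin has few unavoidable edges. It is natural to iterate, as in the Magnus embedding \cite{Mag39}: whenever the path crosses an edge $u$, switch a lamp at $u$ labelled by the current flow. A distant lamp then remembers how it was reached, much as in the wall structures of Cornulier, Stalder and Valette on wreath products \cite{CSV12}. But the defect reappears, since a lamp close to the origin may be labelled by a short distant cycle.

The new ingredient is to truncate the labels from the point of view of an observer. An observer located at an edge $y$ keeps, from the label of a lamp at $u$, only the flow on those edges that are no farther from $y$ than $u$ is. The lamps close to $y$ then carry a finite amount of information. The lamps far from $y$ still remember that the path crossed every sphere on its way to them. In a third layer, we record what the observer at $y$ sees whenever the path crosses $y$. This layer determines the first two, and it has only finitely many possible values as soon as some given sphere contains no unavoidable edge.

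\paragraph{Plan of the article.} Section~\ref{section:Prel} contains what we need about Hamming graphs and Fox derivatives. The group $G$ is constructed in Section~\ref{section:Extension}, and its unavoidable edges are counted in Section~\ref{section:Unavoidable}. In Section~\ref{section:Proof}, we deduce Theorem~\ref{thm:Main}, whose proof uses no external result, and the two corollaries. Theorem~\ref{thm:Sharp} is proved in Section~\ref{section:Sharp}.

\section{Preliminaries}\label{section:Prel}

\subsection{Hamming graphs}

A \emph{Hamming graph} is a connected component of a product of complete graphs. The factors may be infinite, and there may be infinitely many of them. Two vertices are adjacent when they differ in exactly one coordinate, and the distance between two vertices is the number of coordinates in which they differ. Hamming graphs are quasi-median. A \emph{hyperplane} of a Hamming graph is the set of all the edges that modify a given coordinate. When all the factors have two vertices, we get a \emph{hypercube}, which is a median graph.

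The following standard construction is the graph of selectors from \cite[Appendix~A]{Gen26}, for an indexed family of characters.

\begin{lemma}\label{lem:Hamming}
Let $G$ be a group, $I$ a $G$-set, and $(\mathscr{C}_i)_{i \in I}$ a family of partitions of $G$, each with at least two parts, such that $g\mathscr{C}_i= \mathscr{C}_{gi}$ for all $g \in G$ and $i \in I$. Assume that
$$\ell(g):= \# \{ i \in I \mid 1 \text{ and } g \text{ lie in distinct parts of } \mathscr{C}_i \}$$
is finite for every $g \in G$. Then:
\begin{itemize}
	\item $G$ acts on a Hamming graph whose hyperplanes are equivariantly indexed by $I$, with a vertex $o$ such that $d(o,go)= \ell(g)$ for every $g \in G$;
	\item $G$ acts on a hypercube, with a vertex $o'$ such that $d(o',go')=2 \ell(g)$ for every $g \in G$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $G$ acts on $\prod_{i \in I} \mathscr{C}_i$ by $(g\sigma)(gi):=g\sigma(i)$. Let $o(i)$ be the part of $\mathscr{C}_i$ containing $1$. Then $(go)(i)$ is the part containing $g$, so $o$ and $go$ differ in exactly $\ell(g)$ coordinates. Viewing each $\mathscr{C}_i$ as the vertex-set of a complete graph, the component of $o$ in the product is therefore $G$-invariant. It is the required Hamming graph.

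Next, $G$ acts on $\Omega:= \{(i,C) \mid i \in I, \ C \in \mathscr{C}_i\}$, and the subset $o':= \{(i,o(i)) \mid i \in I\}$ satisfies $|o' \triangle go'|=2\ell(g)$. The subsets of $\Omega$ at finite symmetric difference from $o'$ are the vertices of the required hypercube.
\end{proof}

\subsection{Flows and Fox derivatives}\label{section:Fox}

Until the end of Section~\ref{section:Unavoidable}, we fix an infinite group $Q$, a finite generating set $S$ of $Q$, and an integer $m \geq 2$. We set $R:= \mathbb{Z}/m\mathbb{Z}$. Given a set $Z$, we denote by $R^{(Z)}$ the group of finitely supported functions $Z \to R$, and by $[z] \in R^{(Z)}$ the indicator function of $z \in Z$. For a group $H$, we write $R \wr H:= R^{(H)} \rtimes H$, where $H$ acts by left translations.

\paragraph{Paths.} Let $X$ be the Cayley graph of $Q$. Its set of edges is $E:= Q \times S$, and $e=(q,s)$ goes from $\iota(e):=q$ to $\tau(e):=qs$. Notice that $Q$ acts freely on $E$ by left multiplication. We denote by $d$ the metric of $X$, and we set $|q|:=d(1,q)$.

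Let $\Phi$ be the free group with basis $E$. A path in $X$ is a word $e_1^{\epsilon_1} \cdots e_n^{\epsilon_n}$ with $e_i \in E$ and $\epsilon_i= \pm 1$, not necessarily reduced, in which each letter starts where the previous one ends. In particular, it defines an element of $\Phi$. The path \emph{avoids} an edge $e$ if $e_i \neq e$ for every $i$, and it \emph{crosses} $e$ otherwise.

\paragraph{Flows.} Let $a : \Phi \to R^{(E)}$ be the morphism defined by $a(e):=[e]$. We refer to $a(\gamma)$ as the \emph{flow} of $\gamma$. If a path $\gamma$ avoids $e$, then $a(\gamma)(e)=0$.

For $r \geq 0$, let $\Sigma_r \subset E$ be the set of edges with exactly one endpoint in the ball $\{q \in Q \mid |q| \leq r\}$. These sets are finite. They are non-empty because $Q$ is infinite. They are pairwise disjoint because the endpoints of an edge of $\Sigma_r$ have lengths $r$ and $r+1$.

\begin{lemma}\label{lem:Flux}
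Let $\gamma$ be a path from $1$ to $q$. If $a(\gamma)$ vanishes on $\Sigma_r$, then $|q| \leq r$.
\end{lemma}

\begin{proof}
Let $\chi : Q \to R$ be the indicator function of $\{x \in Q \mid |x|>r\}$. Summing the increments of $\chi$ along $\gamma$ gives
$$\chi(q)= \chi(q)-\chi(1)= \sum_{e \in \Sigma_r} a(\gamma)(e) \big( \chi(\tau(e))- \chi(\iota(e)) \big) = 0. \qedhere$$
\end{proof}

\paragraph{Fox derivatives.} Let $\theta : \Phi \to H$ be a morphism and $e \in E$ an edge. Consider the morphism $\Phi \to R \wr H$ that sends $e$ to $([1],\theta(e))$ and every other $f \in E$ to $(0,\theta(f))$. We write it as
$$\gamma \mapsto \left( \partial_e^\theta(\gamma), \theta(\gamma) \right).$$
The map $\partial_e^\theta : \Phi \to R^{(H)}$ is the Fox derivative with respect to $e$, evaluated through $\theta$ \cite{Fox53}.

\begin{lemma}\label{lem:Fox}
Let $\theta : \Phi \to H$ be a morphism, $e \in E$ an edge, and $\gamma$ a path.
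\begin{itemize}
	\item[(i)] Every element of the support of $\partial_e^\theta(\gamma)$ is equal to $\theta(\alpha)$ for some (possibly trivial) initial subpath $\alpha$ of $\gamma$ that ends at $\iota(e)$.
	\item[(ii)] For every morphism $\rho : H \to H'$, the element $\partial_e^{\rho \circ \theta}(\gamma)$ is the image of $\partial_e^\theta(\gamma)$ under the linear map $[h] \mapsto [\rho(h)]$.
	\item[(iii)] The sum of the values of $\partial_e^\theta(\gamma)$ is $a(\gamma)(e)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\gamma= e_1^{\epsilon_1} \cdots e_n^{\epsilon_n}$ and let $\gamma_i$ be its initial subpath of length $i$. Since $\partial_e^\theta(e^{-1})= - [\theta(e)^{-1}]$, multiplying in $R \wr H$ gives
$$\partial_e^\theta(\gamma)= \sum_{e_i=e, \ \epsilon_i=1} [\theta(\gamma_{i-1})] \ - \sum_{e_i=e, \ \epsilon_i=-1} [\theta(\gamma_i)].$$
All the subpaths appearing in this formula end at $\iota(e)$. The three assertions follow.
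\end{proof}

\section{An extension with three layers}\label{section:Extension}

In this section, we construct the group $G$ of Theorem~\ref{thm:Main}. An element of $G$ will be a path starting at $1$, of which we retain only the endpoint and three layers of invariants.

\paragraph{The first layer.} It is the flow $a$. We will also need truncated flows. Given two edges $y,u \in E$, set
$$D(y,u):= \{ e \in E \mid d(\iota(y),\iota(e)) \leq d(\iota(y),\iota(u)) \} \quad \text{and} \quad A_{y,u}:= R^{D(y,u)}.$$
The set $D(y,u)$ is finite, so $A_{y,u}$ is a finite abelian group. Let $a_{y,u} : \Phi \to A_{y,u}$ be the composition of $a$ with the restriction map $R^{(E)} \to A_{y,u}$.

\paragraph{The second layer.} For $y,u \in E$, set
$$b_{y,u}:= \partial_u^{a_{y,u}} : \Phi \to R^{(A_{y,u})}.$$
We gather these maps for a fixed $y$. Define
$$B_y:= \Big( \bigoplus_{u \in E} R^{(A_{y,u})} \Big) \rtimes R^{(E)},$$
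where $R^{(E)}$ acts on $R^{(A_{y,u})}$ by translations, through the restriction map $R^{(E)} \to A_{y,u}$. For a given $\gamma \in \Phi$, we have $b_{y,u}(\gamma)=0$ unless $u$ is one of the finitely many letters occurring in $\gamma$. So we can define
$$b_y : \Phi \to B_y, \qquad \gamma \mapsto \big( (b_{y,u}(\gamma))_{u \in E}, \ a(\gamma) \big).$$
This is a morphism, because each $(b_{y,u},a_{y,u}) : \Phi \to R \wr A_{y,u}$ is one.

\paragraph{The third layer.} For $y \in E$, set
$$c_y:= \partial_y^{b_y} : \Phi \to R^{(B_y)} \quad \text{and} \quad \psi_y:=(c_y,b_y) : \Phi \to R \wr B_y.$$
Finally, set
$$N:= \bigcap_{y \in E} \ker(\psi_y) \quad \text{and} \quad L:= \Phi/N.$$

\begin{lemma}\label{lem:L}
The group $L$ has a normal series of length three whose factors are abelian of exponent dividing $m$. The action of $Q$ on $E$ induces an action of $Q$ on $L$ by automorphisms.
\end{lemma}

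\begin{proof}
Each $R \wr B_y$ has such a series, with factors $R^{(B_y)}$, $\bigoplus_u R^{(A_{y,u})}$ and $R^{(E)}$. The property passes to direct products and to subgroups, and $L$ embeds into $\prod_y R \wr B_y$.

Every $q \in Q$ permutes $E$, and so defines an automorphism $\gamma \mapsto q\gamma$ of $\Phi$. Since $q$ is an isometry of $X$, we have $qD(y,u)=D(qy,qu)$. Hence, by relabelling the edges, $q$ induces isomorphisms $A_{y,u} \to A_{qy,qu}$, then $B_y \to B_{qy}$, and then $R \wr B_y \to R \wr B_{qy}$. The last one sends $\psi_y(e)$ to $\psi_{qy}(qe)$ for every $e \in E$, and therefore $\psi_y(\gamma)$ to $\psi_{qy}(q\gamma)$ for every $\gamma \in \Phi$. Thus $q \ker(\psi_y)= \ker(\psi_{qy})$, and $N$ is $Q$-invariant.
\end{proof}

\begin{definition}\label{def:G}
Let $G$ be the subgroup of $L \rtimes Q$ generated by the elements $\tilde{s}:=(e_sN,s)$, $s \in S$, where $e_s$ denotes the edge $(1,s)$. Let $\pi : G \to Q$ be the projection onto the second coordinate, and let $K:= \ker(\pi) = G \cap L$.
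\end{definition}

Let $\gamma$ be the path that starts at $1$ and is labelled by a word $s_1^{\epsilon_1} \cdots s_n^{\epsilon_n}$, and let $q$ be its endpoint. By induction on $n$, we have
$$\tilde{s}_1^{\epsilon_1} \cdots \tilde{s}_n^{\epsilon_n} = (\gamma N, q).$$
We say that $\gamma$ \emph{represents} this element of $G$. In other words, the Cayley graph $\tilde{X}$ of $G$, with set of edges $G \times S$, covers $X$, and the paths representing $g$ are the projections of the paths from $1$ to $g$ in $\tilde{X}$.

By definition of $N$, each of the maps $a$, $b_{y,u}$, $b_y$, $c_y$ takes the same value on all the paths representing a given $g \in G$. We denote these values by $a(g)$, $b_{y,u}(g)$, $b_y(g)$, $c_y(g)$.

\begin{lemma}\label{lem:Determined}
An element $g \in G$ is determined by $\pi(g)$ and the family $(c_y(g))_{y \in E}$.
\end{lemma}

\begin{proof}
By construction, $g$ is determined by $\pi(g)$, the $c_y(g)$ and the $b_y(g)$. So it suffices to recover $a(g)$ and the $b_{y,u}(g)$ from the third layer. Fix $y,u \in E$. By Lemma~\ref{lem:Fox}(iii), $a(g)(u)$ is the sum of the values of $c_u(g)$. Next, we have $a_{y,u}= \rho \circ b_u$, where $\rho$ is the composition $B_u \to R^{(E)} \to A_{y,u}$. By Lemma~\ref{lem:Fox}(ii), the value of $b_{y,u}= \partial_u^{\rho \circ b_u}$ at $g$ is determined by the value of $c_u= \partial_u^{b_u}$ at $g$.
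\end{proof}

\section{Unavoidable edges}\label{section:Unavoidable}

We now show that long elements of $G$ have many unavoidable edges.

\begin{definition}
An edge of $X$ is \emph{unavoidable} for $g \in G$ if it is crossed by every path representing $g$. We denote by $U(g)$ the set of these edges.
\end{definition}

The set $U(g)$ is finite, as it is contained in the set of edges of any one path representing $g$.

\begin{prop}\label{prop:Finite}
For every $r \geq 0$, there are only finitely many $g \in G$ such that $U(g) \cap \Sigma_r = \emptyset$.
\end{prop}

The assumption says that each edge of $\Sigma_r$ is avoided by some path representing $g$, where the path may depend on the edge. We first study the same condition in $B_y$.

\begin{definition}
Given $r \geq 0$ and $y \in E$, let $Z_r(y)$ be the set of the elements $\beta \in B_y$ with the following property: for every $e \in \Sigma_r$, there exists a path $\alpha_e$ from $1$ to $\iota(y)$ that avoids $e$ and satisfies $b_y(\alpha_e)= \beta$.
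\end{definition}

The next lemma is where the truncation is used.

\begin{lemma}\label{lem:Observer}
The set $Z_r(y)$ is empty if $|\iota(y)|>r$, and it is finite otherwise.
\end{lemma}

\begin{proof}
Let $\beta= ((\beta_u)_{u \in E}, \varphi)$ be an element of $Z_r(y)$, and fix paths $\alpha_e$, $e \in \Sigma_r$, as in the definition. All of them have flow $\varphi$. For each $e \in \Sigma_r$, we have $\varphi(e)=a(\alpha_e)(e)=0$. Applying Lemma~\ref{lem:Flux} to any one of the $\alpha_e$, we get $|\iota(y)| \leq r$. This proves the first assertion.

\begin{claim}\label{claim:Far}
If $u \in E$ satisfies $|\iota(u)| > 3r$, then $\beta_u=0$ and $\varphi(u)=0$.
\end{claim}

For every $e \in \Sigma_r$, we have
$$d(\iota(y),\iota(e)) \leq r+(r+1) \leq |\iota(u)|- |\iota(y)| \leq d(\iota(y),\iota(u)).$$
Hence $\Sigma_r \subset D(y,u)$. Suppose that the support of $\beta_u$ contains an element $f \in A_{y,u}$. Recall that $f$ is a function $D(y,u) \to R$.

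Let $e \in \Sigma_r$. Since $\beta_u= \partial_u^{a_{y,u}}(\alpha_e)$, Lemma~\ref{lem:Fox}(i) provides an initial subpath $\alpha_e'$ of $\alpha_e$ that ends at $\iota(u)$ and whose flow agrees with $f$ on $D(y,u)$. This subpath avoids $e$, so $f(e)=0$. As $e$ was arbitrary, $f$ vanishes on the whole of $\Sigma_r$. Consequently, any one of the $\alpha_e'$ is a path from $1$ to $\iota(u)$ whose flow vanishes on $\Sigma_r$. Lemma~\ref{lem:Flux} gives $|\iota(u)| \leq r$, a contradiction.

So $\beta_u=0$. By Lemma~\ref{lem:Fox}(iii), $\varphi(u)$ is the sum of the values of $\beta_u$, so it vanishes too. This proves Claim~\ref{claim:Far}.

Thus, an element of $Z_r(y)$ is determined by the pairs $(\beta_u, \varphi(u))$ with $|\iota(u)| \leq 3r$. There are finitely many such edges $u$, and each pair lies in the finite set $R^{(A_{y,u})} \times R$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Finite}.]
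Let $g \in G$ satisfy $U(g) \cap \Sigma_r= \emptyset$. For every $e \in \Sigma_r$, choose a path $\gamma_e$ that represents $g$ and avoids $e$. Then $a(g)(e)=a(\gamma_e)(e)=0$ for every $e \in \Sigma_r$, so $|\pi(g)| \leq r$ by Lemma~\ref{lem:Flux}.

Let $y \in E$ and let $\beta$ belong to the support of $c_y(g)$. For every $e \in \Sigma_r$, we have $c_y(g)= \partial_y^{b_y}(\gamma_e)$. So, by Lemma~\ref{lem:Fox}(i), $\beta=b_y(\alpha_e)$ for some initial subpath $\alpha_e$ of $\gamma_e$ that ends at $\iota(y)$. This subpath avoids $e$. Hence $\beta \in Z_r(y)$.

We have shown that the family $(c_y(g))_{y \in E}$ belongs to $\prod_{y \in E} R^{(Z_r(y))}$. By Lemma~\ref{lem:Observer}, all the factors of this product are finite and all but finitely many are trivial. So there are only finitely many possibilities for $\pi(g)$ and $(c_y(g))_{y \in E}$, and Lemma~\ref{lem:Determined} concludes the proof.
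\end{proof}

\begin{cor}\label{cor:Proper}
For every $n \geq 0$, the set $\{ g \in G \mid |U(g)| \leq n\}$ is finite.
\end{cor}

\begin{proof}
The sets $\Sigma_0, \ldots, \Sigma_n$ are pairwise disjoint, so a set of at most $n$ edges misses one of them. Now apply Proposition~\ref{prop:Finite} for $r=0, \ldots, n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main} and of its corollaries}\label{section:Proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
If $Q$ is finite, let $G:=Q$ act on a single vertex. Otherwise, take a generating set $S$ with at most $k$ elements, and let $G$, $\pi$ and $K$ be given by Definition~\ref{def:G}. The morphism $\pi$ is surjective, $G$ is generated by $k$ elements, and Lemma~\ref{lem:L} shows that $K \leq L$ is solvable of derived length $\leq 3$ and has exponent dividing $m^3$.

For $e \in E$, delete from the Cayley graph $\tilde{X}$ all the edges that project to $e$. Let $\mathscr{C}_e$ be the partition of $G$ given by the connected components of the resulting graph. We have $g\mathscr{C}_e= \mathscr{C}_{\pi(g)e}$ for every $g \in G$. The function $g \mapsto a(g)(e)$ is constant on each part of $\mathscr{C}_e$, and it takes distinct values at the two endpoints of a lift of $e$. So $\mathscr{C}_e$ has at least two parts.

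The elements $1$ and $g$ lie in the same part of $\mathscr{C}_e$ if and only if some path representing $g$ avoids $e$, i.e.\ if and only if $e \notin U(g)$. Therefore, Lemma~\ref{lem:Hamming} applies with $I=E$ and $\ell(g)=|U(g)|$. It provides actions of $G$ on a Hamming graph and on a hypercube, and both are proper by Corollary~\ref{cor:Proper}. The hyperplanes of the Hamming graph are equivariantly indexed by $E$, on which $Q$ acts freely, so each of them has stabiliser $K$.
\end{proof}

\begin{remark}
Assume that $Q$ is an infinite torsion group. Then, in the terminology of \cite{Gen26}, $K$ is coarsely separating but does not have codimension one. Indeed, the number of relative ends $e(G,K)$ is the number of ends of $Q$, which is one by Stallings' theorem. On the other hand, fix an edge $f=(q,s)$. It is crossed exactly once by a cycle labelled by a power of $s$, so each of the $m$ disjoint sets $\{g \in G \mid a(g)(f)=i\}$, $i \in R$, surjects onto $Q$. The boundaries of these sets lie in two cosets of $K$. Hence the number of coends satisfies $\tilde{e}(G,K) \geq m$, by \cite[Section~2.2]{Gen26}. So a single coarsely separating solvable subgroup can account for a proper action of a torsion group.
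\end{remark}

\begin{proof}[Proof of Corollary~\ref{cor:Burnside}.]
In each case, we apply Theorem~\ref{thm:Main} to a suitable infinite group $Q$. If $Q$ has exponent dividing $n$, then $G$ has exponent dividing $m^3n$.

For the first item, take $m=2$ and let $Q$ be the free Burnside group $B(2,n)$. For odd $n \geq 665$, it is infinite \cite{Adi79} and non-amenable \cite{Adi82}, and so is $G$.

For the second item, take $m=p$ and $Q=B(2,p^j)$. This group is infinite for $j$ large, by \cite{Adi79} if $p$ is odd and by \cite{Iva94,Lys96} if $p=2$.

For the third item, take $m=2$ and let $Q$ be the first Grigorchuk group, which is an infinite amenable $2$-group \cite{Gri84}. Since $K$ is a solvable $2$-group, $G$ is an amenable $2$-group.

For the fourth item, let $Q$ be a finitely generated group of finite exponent that coarsely contains an expander, as constructed by Coulon and Gruber \cite{CG19}. Such a group is not exact. Since $K$ is amenable, $C_r^*(Q)$ is a quotient of $C_r^*(G)$. Quotients of exact $C^*$-algebras are exact by a theorem of Kirchberg (see \cite[Chapter~9]{BO08}), so $G$ is not exact.
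\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Quotient}.]
Let $Q$ be a finitely generated group that does not coarsely embed into a Hilbert space, such as the one from \cite{CG19}. In particular, $Q$ does not have the Haagerup property. Let $G$ and $K$ be given by Definition~\ref{def:G} with $m=2$. Set $K_0:=K$, and let $K_{i+1}$ be generated by the squares of the elements of $K_i$. These subgroups are normal in $G$, each $K_i/K_{i+1}$ is abelian of exponent dividing two, and $K_3=\{1\}$ by Lemma~\ref{lem:L}. The group $G/K_3=G$ has both properties and $G/K_0=Q$ has neither. So each property is lost along one of the three quotient maps $G/K_{i+1} \to G/K_i$.
\end{proof}

\section{Derived length two versus derived length three}\label{section:Sharp}

In this section, we prove Theorem~\ref{thm:Sharp}. The notation of the previous sections is no longer in force.

Say that a subset $T$ of a countable group $G$ is \emph{rigid} if every sequence of normalised positive definite functions on $G$ that converges pointwise to $1$ converges uniformly on $T$. This is the relative Property (T) for subsets of \cite{Cor06}. We use the following standard facts, for which we refer to \cite{BHV08,CCJJV01,Cor06}.
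\begin{itemize}
	\item A finite union of rigid subsets is rigid.
	\item A group with Property (T) is a rigid subset of itself.
	\item In a group with the Haagerup property, rigid subsets are finite.
	\item The Haagerup property passes to quotients by finite normal subgroups.
\end{itemize}

Our first lemma adapts the arguments on spectral measures from \cite{CI11,CT11}.

\begin{lemma}\label{lem:Rigid}
Let $G$ be a countable group and $A \leq M$ two normal subgroups of $G$, with $A$ abelian. Let $F \leq A$ be a finite subgroup normalised by $M$, and $T \subset G$ a subset whose image in $G/M$ is rigid. Then $\bigcup_{t \in T} tFt^{-1}$ is rigid in $G$.
\end{lemma}

\begin{proof}
Let $\phi_n$ be normalised positive definite functions on $G$ converging pointwise to $1$. Write $\phi_n(g)= \langle \rho_n(g)\xi_n,\xi_n \rangle$ for a unitary representation $\rho_n$ and a unit vector $\xi_n$. For $z=gM \in G/M$, the subgroup $F_z:=gFg^{-1}$ depends only on $z$. Let
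$$P_{n,z}:= \frac{1}{|F|} \sum_{f \in F_z} \rho_n(f)$$
be the projection onto its fixed vectors. Since all the $F_z$ lie in $A$, these projections commute for a fixed $n$. So they have a joint spectral measure $P_n$ on $\{0,1\}^{G/M}$, for which $P_{n,z}=P_n(W_z)$, where $W_z:=\{\omega \mid \omega(z)=1\}$. Consider the probability measure $\mu_n:= \langle P_n(\cdot) \xi_n,\xi_n \rangle$.

The group $G$ acts on $\{0,1\}^{G/M}$ by shifts, through $G/M$. For every Borel set $W$, we have $\rho_n(g)P_n(W)\rho_n(g)^{-1}=P_n(gW)$, and so
$$|g_*\mu_n(W)- \mu_n(W)| \leq 2 \| \rho_n(g)\xi_n- \xi_n\|.$$
Hence $\|z_*\mu_n- \mu_n\| \to 0$ in total variation, for every $z \in G/M$.

\begin{claim}\label{claim:Uniform}
The convergence $\|t_*\mu_n- \mu_n\| \to 0$ is uniform over $t \in T$.
\end{claim}

Let $\nu_n$ be a convex combination, with positive coefficients, of all the translates of $\mu_n$. It is quasi-invariant, so we have a Koopman representation $\kappa_n$ of $G/M$ on $L^2(\nu_n)$. The unit vector $\eta_n:= \sqrt{d\mu_n/d\nu_n}$ satisfies $\kappa_n(z)\eta_n= \sqrt{d(z_*\mu_n)/d\nu_n}$, which gives
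$$\| \kappa_n(z)\eta_n- \eta_n\|^2 \leq \|z_*\mu_n- \mu_n\| \leq 2 \| \kappa_n(z) \eta_n- \eta_n\|.$$
By the first inequality, the functions $\langle \kappa_n(\cdot)\eta_n,\eta_n \rangle$ converge pointwise to $1$ on $G/M$. So they converge uniformly on the image of $T$, and the second inequality proves Claim~\ref{claim:Uniform}.

Now, $t_*\mu_n(W_{tM})= \mu_n(W_M)= |F|^{-1} \sum_{f \in F} \phi_n(f)$ does not depend on $t$ and tends to $1$. By Claim~\ref{claim:Uniform}, $\|P_{n,tM}\xi_n\|^2= \mu_n(W_{tM})$ tends to $1$ uniformly over $t \in T$. Since
$$\|\rho_n(f)\xi_n-\xi_n\| \leq 2 \|\xi_n- P_{n,tM}\xi_n\| \quad \text{for every } f \in tFt^{-1},$$
we conclude that $\phi_n$ converges to $1$ uniformly on $\bigcup_{t \in T} tFt^{-1}$.
\end{proof}

Our second lemma uses the median graph itself, and not only the Haagerup property.

\begin{lemma}\label{lem:FiniteNormal}
Let $G$ be a finitely generated group acting properly on a median graph. Then the union $V$ of the finite normal subgroups of $G$ is finite.
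\end{lemma}

\begin{proof}
Let $\Omega$ be the set of halfspaces of the median graph, and $H \subset \Omega$ the set of those containing a given vertex $o$. Then $|gH \triangle H|=2d(o,go)$ for every $g \in G$, and we have to bound this quantity on $V$. Consider the Schreier graph of $G \curvearrowright \Omega$ with respect to a finite generating set. Only finitely many of its edges, say $c$, join $H$ to its complement. In particular, only finitely many $G$-orbits meet both $H$ and its complement, and the other orbits do not contribute to $|gH \triangle H|$. So it suffices to fix an orbit $O$, to set $H_O:=H \cap O$, and to bound $|gH_O \triangle H_O|$ for $g \in V$. This is clear if $H_O$ or $O \setminus H_O$ is finite, so assume that both are infinite.

Let $F$ be a finite normal subgroup of $G$. Its orbits in $O$ all have the same size $n(F)$, and $O \to F \backslash O$ is a covering of Schreier graphs with $n(F)$ sheets. An $F$-orbit meeting both $H_O$ and $O \setminus H_O$ intersects the finite set $\bigcup_{f \in F} (fH \triangle H)$, so there are only finitely many such orbits. Therefore, some $F$-orbit is contained in $H_O$, and some other one is contained in $O \setminus H_O$. An embedded path joining them in $F \backslash O$ lifts to $n(F)$ disjoint paths from $H_O$ to $O \setminus H_O$. Hence $n(F) \leq c$.

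Choose $F$ with $n(F)$ maximal. For any finite normal subgroup $F'$, the finite normal subgroup $FF'$ must have the same orbits in $O$ as $F$. So $V$ preserves every $F$-orbit in $O$, and in particular it preserves $FH_O$. Since $FH_O \setminus H_O$ is finite, the bound $|gH_O \triangle H_O| \leq 2 |FH_O \setminus H_O|$, valid for all $g \in V$, concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sharp}.]
Assume for contradiction that $G$ acts properly on a median graph. In particular, $G$ has the Haagerup property. Set $K':=[K,K]$ and $\bar{G}:=G/K'$. Both $K'$ and $K/K'$ are abelian torsion groups.

\begin{claim}\label{claim:Top}
For every $x \in K/K'$, the conjugacy class of $x$ in $\bar{G}$ is rigid.
\end{claim}

This is Lemma~\ref{lem:Rigid} applied in $\bar{G}$, with $A=M=K/K'$, $F= \langle x \rangle$ and $T= \bar{G}$. The lemma applies because $Q$ has Property (T).

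\begin{claim}\label{claim:Bottom}
The subgroup $K'$ is finite.
\end{claim}

Since $G$ is finitely generated and $Q$ is finitely presented, $K$ is generated by a union $T$ of finitely many conjugacy classes of $G$. By Claim~\ref{claim:Top}, the image of $T$ in $\bar{G}$ is rigid.

Let $v \in K'$. By Lemma~\ref{lem:Rigid} with $A=M=K'$ and $F= \langle v \rangle$, the set $\{tvt^{-1} \mid t \in T\}$ is rigid in $G$, hence finite. The centraliser $C_K(v)$ contains $K'$, so $K/C_K(v)$ is an abelian torsion group. It is generated by the image of $T$, which we have just shown to be finite. So $K/C_K(v)$ is finite. Consequently, the $K$-conjugates of $v$ generate a finite subgroup $F_v \leq K'$, which is normalised by $K$.

We apply Lemma~\ref{lem:Rigid} again, with $A=K'$, $M=K$, $F=F_v$, and with the whole of $G$ in the role of $T$. It shows that the $G$-conjugacy class of $v$ is rigid, hence finite. This class generates a finite normal subgroup of $G$, because $K'$ is abelian and torsion. As $v$ was arbitrary, Claim~\ref{claim:Bottom} follows from Lemma~\ref{lem:FiniteNormal}.

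By Claim~\ref{claim:Bottom}, $\bar{G}$ has the Haagerup property. So, by Claim~\ref{claim:Top}, every element of $K/K'$ has a finite conjugacy class, and therefore lies in a finite normal subgroup of $\bar{G}$. Taking preimages, every element of $K$ lies in a finite normal subgroup of $G$. By Lemma~\ref{lem:FiniteNormal}, $K$ is finite. But then $Q$ is an infinite group with both the Haagerup property and Property (T), a contradiction.
\end{proof}

The groups of Corollary~\ref{cor:Burnside} have infinite solvable normal subgroups, and the construction multiplies exponents. So our method leaves the following question open.

\begin{question}
Can an infinite free Burnside group act properly on a median graph? Can a finitely generated group of prime exponent act on a median graph with unbounded orbits?
\end{question}

\addcontentsline{toc}{section}{References}

{\footnotesize
\begin{thebibliography}{CCJJV01}

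\bibitem[Adi79]{Adi79}
S.~Adian.
\newblock {\em The Burnside problem and identities in groups}.
\newblock Springer, 1979.

\bibitem[Adi82]{Adi82}
S.~Adian.
\newblock Random walks on free periodic groups.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 46:1139--1149, 1982.

\bibitem[AG\v{S}12]{AGS12}
G.~Arzhantseva, E.~Guentner, and J.~\v{S}pakula.
\newblock Coarse non-amenability and coarse embeddings.
\newblock {\em Geom. Funct. Anal.}, 22:22--36, 2012.

\bibitem[AO14]{AO14}
G.~Arzhantseva and D.~Osajda.
\newblock Graphical small cancellation groups with the Haagerup property.
\newblock {\em arXiv:1404.6807}, 2014.

\bibitem[BHV08]{BHV08}
B.~Bekka, P.~de~la Harpe, and A.~Valette.
\newblock {\em Kazhdan's property (T)}.
\newblock Cambridge University Press, 2008.

\bibitem[BO08]{BO08}
N.~Brown and N.~Ozawa.
\newblock {\em $C^*$-algebras and finite-dimensional approximations}.
\newblock American Mathematical Society, 2008.

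\bibitem[CCJJV01]{CCJJV01}
P.-A. Cherix, M.~Cowling, P.~Jolissaint, P.~Julg, and A.~Valette.
\newblock {\em Groups with the Haagerup property}.
\newblock Birkh\"auser, 2001.

\bibitem[CG19]{CG19}
R.~Coulon and D.~Gruber.
\newblock Small cancellation theory over Burnside groups.
\newblock {\em Adv. Math.}, 353:722--775, 2019.

\bibitem[Cho80]{Cho80}
C.~Chou.
\newblock Elementary amenable groups.
\newblock {\em Illinois J. Math.}, 24:396--407, 1980.

\bibitem[CI11]{CI11}
I.~Chifan and A.~Ioana.
\newblock On relative property (T) and Haagerup's property.
\newblock {\em Trans. Amer. Math. Soc.}, 363:6407--6420, 2011.

\bibitem[Cor06]{Cor06}
Y.~Cornulier.
\newblock Relative Kazhdan property.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 39:301--333, 2006.

\bibitem[Cor13]{Cor13}
Y.~Cornulier.
\newblock Group actions with commensurated subsets, wallings and cubings.
\newblock {\em arXiv:1302.5982}, 2013.

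\bibitem[CSV12]{CSV12}
Y.~Cornulier, Y.~Stalder, and A.~Valette.
\newblock Proper actions of wreath products and generalizations.
\newblock {\em Trans. Amer. Math. Soc.}, 364:3159--3184, 2012.

\bibitem[CT11]{CT11}
Y.~Cornulier and R.~Tessera.
\newblock A characterization of relative Kazhdan property T for semidirect products with abelian groups.
\newblock {\em Ergodic Theory Dynam. Systems}, 31:793--805, 2011.

\bibitem[Fox53]{Fox53}
R.~Fox.
\newblock Free differential calculus. I.
\newblock {\em Ann. of Math.}, 57:547--560, 1953.

\bibitem[Gen26]{Gen26}
A.~Genevois.
\newblock Relative numbers of ends and quasi-median graphs.
\newblock {\em arXiv preprint}, April 2026.

\bibitem[GLU24]{GLU24}
A.~Genevois, A.~Lonjou, and C.~Urech.
\newblock Cremona groups over finite fields, Neretin groups, and non-positively curved cube complexes.
\newblock {\em Int. Math. Res. Not.}, 2024.

\bibitem[Gri84]{Gri84}
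R.~Grigorchuk.
\newblock Degrees of growth of finitely generated groups and the theory of invariant means.
\newblock {\em Izv. Akad. Nauk SSSR Ser. Mat.}, 48:939--985, 1984.

\bibitem[HK01]{HK01}
N.~Higson and G.~Kasparov.
\newblock $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space.
\newblock {\em Invent. Math.}, 144:23--74, 2001.

\bibitem[Iva94]{Iva94}
S.~Ivanov.
\newblock The free Burnside groups of sufficiently large exponents.
\newblock {\em Internat. J. Algebra Comput.}, 4:1--308, 1994.

\bibitem[Lys96]{Lys96}
I.~Lysenok.
\newblock Infinite Burnside groups of even exponent.
\newblock {\em Izv. Math.}, 60:453--654, 1996.

\bibitem[Mag39]{Mag39}
W.~Magnus.
\newblock On a theorem of Marshall Hall.
\newblock {\em Ann. of Math.}, 40:764--768, 1939.

\bibitem[Osa18]{Osa18}
D.~Osajda.
\newblock Group cubization (with an appendix by M.~Pichot).
\newblock {\em Duke Math. J.}, 167:1049--1055, 2018.

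\bibitem[Osa20]{Osa20}
D.~Osajda.
\newblock Small cancellation labellings of some infinite graphs and applications.
\newblock {\em Acta Math.}, 225:159--191, 2020.

\bibitem[Rip82]{Rip82}
E.~Rips.
\newblock Subgroups of small cancellation groups.
\newblock {\em Bull. London Math. Soc.}, 14:45--47, 1982.

\bibitem[Sag95]{Sag95}
M.~Sageev.
\newblock Ends of group pairs and non-positively curved cube complexes.
\newblock {\em Proc. London Math. Soc.}, 71:585--617, 1995.

\bibitem[Sch22]{Sch22}
G.~Schneeberger.
\newblock Proper actions of Grigorchuk groups on a CAT(0) cube complex.
\newblock {\em arXiv:2207.04980}, 2022.

\bibitem[SW05]{SW05}
M.~Sageev and D.~Wise.
\newblock The Tits alternative for CAT(0) cubical complexes.
\newblock {\em Bull. London Math. Soc.}, 37:706--710, 2005.

\bibitem[Wis04]{Wis04}
D.~Wise.
\newblock Cubulating small cancellation groups.
\newblock {\em Geom. Funct. Anal.}, 14:150--214, 2004.

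\end{thebibliography}
}

\end{document}
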